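\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bff}{\mathbf f}
\newcommand{\ba}{\mathbf a}
\newcommand{\be}{\mathbf e}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Anisotropic perturbations of the Navier-Lam\'e operator]{Unique continuation and embedded eigenvalues for anisotropic perturbations of the Navier-Lam\'e operator}
\author{Claude}
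\date{Autonomous unpublished manuscript}
\subjclass[2010]{Primary 35J47, 35B60, 74B05. Secondary 35P25.}
\keywords{Elasticity system, unique continuation, limiting absorption principle.}

\begin{abstract}
We settle the weak unique continuation problem for the system of anisotropic linear elasticity. In dimension $d\ge3$ unique continuation fails for smooth elasticity tensors arbitrarily close to the Navier-Lam\'e tensor. In dimension 3 there is also a smooth, compactly supported perturbation of the Navier-Lam\'e operator with a compactly supported eigenfunction. For this medium the limiting absorption principle, the estimates of Mizohata-Takeuchi type and the uniqueness of outgoing solutions are all false. In dimension 2 we prove all these properties for tensors of class $C^{1,1}$, with no condition on the anisotropy, and we show that unique continuation fails in $C^{1,\alpha}$ for every $\alpha<1$.
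\end{abstract}
\maketitle

\section{Introduction and statement of results}

Time-harmonic waves in a homogeneous isotropic solid are described by the Navier-Lam\'e equation
\begin{equation}\label{free}
\Delta^*\bu+\omega^2\bu=\bff,\qquad \Delta^*=\mu\Delta+(\lambda+\mu)\nabla\Div .
\end{equation}
We fix Lam\'e constants with $\mu>0$ and $d\lambda+2\mu>0$. For $\omega>0$ and $\bff\in C_0^\infty(\R^d)$ there is exactly one \emph{outgoing} solution, that is, one satisfying the Kupradze radiation conditions. Barcel\'o, Ruiz, Vilela and Wright \cite[Theorems 1.1 and 1.2]{BRVW} proved that for $d=2,3$ this solution satisfies
\begin{equation}\label{MT}
\int_{\R^d}\big(\omega^2|\bu|^2+|\nabla\bu|^2\big)V\le c\,|||V|||^2\int_{\R^d}|\bff|^2V^{-1},\qquad V\in\mathcal T_{rad}(\R^d).
\end{equation}
Here $2|||V|||$ is the supremum of the integrals over lines of the least radial majorant of $V\ge0$, and the radial Mizohata-Takeuchi class $\mathcal T_{rad}$ is defined by $|||V|||<\infty$. The analogue for the Laplacian is due to Barcel\'o, Ruiz and Vega \cite{BRV}. For general weights the Mizohata-Takeuchi conjecture is now known to be false (see \cite{Ca} and \cite{CGK}).

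Estimates such as \eqref{MT} serve as the starting point for the scattering theory of inhomogeneous media. An elastic medium is given by an \emph{elasticity tensor}: a real tensor field with $C_{ijkl}=C_{jikl}=C_{klij}$ which is, at each point, positive definite on symmetric matrices. The equation becomes
\begin{equation}\label{eq}
\Delta_C\bu+\omega^2\bu=\bff,\qquad \Delta_C\bu=\Div\big(C\eps(\bu)\big),\quad \eps(\bu)=\tfrac12(\nabla\bu+\nabla\bu^t),
\end{equation}
and $\Delta^*$ corresponds to $C_*\eps=\lambda(\tr\eps)\mathrm I+2\mu\eps$. If $C=C_*$ outside a ball, the outgoing problem obeys the Fredholm alternative, and by Rellich's lemma an outgoing solution with $\bff=0$ vanishes outside the ball (see \cite{Le}, \cite{BHSY}). What remains is the question of \emph{unique continuation}: must a solution which vanishes on an open set vanish identically?

For isotropic media the answer is affirmative. This was shown by Weck \cite{We} and by Dehman and Robbiano \cite{DR}, and Lipschitz Lam\'e coefficients are enough \cite{LNUW}. For analytic tensors it follows from analytic regularity. In the plane, Nakamura and Wang \cite{NW} proved it for anisotropic tensors under a generic condition on the eigenvectors of the symbol. The difficulty in the general case is that complex characteristic roots may collide and lose their smoothness, so that the theorems of Carleman \cite{Car} and Calder\'on \cite{Cal} do not apply. Pli\'s \cite{Pl} found smooth elliptic equations without unique continuation, but his operators do not have the form \eqref{eq}. To our knowledge, the question for general smooth elasticity tensors has remained open in every dimension $d\ge2$.

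In this article we answer it. Our main results are the following.

\begin{theorem}\label{T1}
Let $\omega>0$ and let $B\subset\R^3$ be an open ball. There exist an elasticity tensor $C\in C^\infty(\R^3)$ with $C=C_*$ outside $B$, and a real field $\bu\in C_0^\infty(B)$, $\bu\not\equiv0$, such that $\Delta_C\bu+\omega^2\bu=0$ in $\R^3$.
\end{theorem}

Thus $\omega^2$ is an eigenvalue embedded in the essential spectrum of $-\Delta_C$, and the medium carries a vibration which never radiates. Outgoing solutions of \eqref{eq} are not unique, and for $\bff=\bu$ there is no solution at all. Since $(\Delta_C+z)^{-1}\bu=(z-\omega^2)^{-1}\bu$, there is no limiting absorption principle at $\omega^2$. The analogue of \eqref{MT} fails for every constant, even with $V=(1+|x|)^{-2}$.

The perturbation in Theorem \ref{T1} is large in a thin layer. Unique continuation itself is destroyed by small perturbations, also in the static case.

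\begin{theorem}\label{T2}
Let $d\ge3$, $\omega\ge0$, $n\in\mathbb N$ and $\eta>0$. There exist a slab $\Omega=\{x\in\R^d:|x_3|<\ell\}$, a smooth elasticity tensor with $\|C-C_*\|_{C^n(\Omega)}<\eta$, and a real solution $\bu\in C^\infty(\Omega)$ of $\Delta_C\bu+\omega^2\bu=0$ whose support is $\Omega\cap\{x_3\ge0\}$.
\end{theorem}

In the plane the answer is the opposite one.

\begin{theorem}\label{T3}
Let $\Omega\subset\R^2$ be open and connected, and let $C\in C^{1,1}_{loc}(\Omega)$ be any elasticity tensor. Suppose that $\bu\in H^2_{loc}(\Omega)$ satisfies $|\Delta_C\bu|\le K(|\bu|+|\nabla\bu|)$ with $K\in L^\infty_{loc}(\Omega)$. If $\bu$ vanishes on a nonempty open set, then $\bu\equiv0$.
\end{theorem}

The class $C^{1,1}$ is optimal in the H\"older scale (see Proposition \ref{sharp}). In particular Lipschitz regularity, which suffices for isotropic media, does not suffice here. From Theorem \ref{T3} and \eqref{MT} we obtain the following.

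\begin{corollary}\label{cor}
Let $C\in C^{1,1}(\R^2)$ be an elasticity tensor equal to $C_*$ outside a disc, and let $\omega>0$. For $\bff\in C_0^\infty(\R^2)$, equation \eqref{eq} has a unique outgoing solution, and
\[
\int_{\R^2}|\bu|^2V\le c(C,\omega)\,|||V|||^2\int_{\R^2}|\bff|^2V^{-1},\qquad V\in\mathcal T_{rad}(\R^2).
\]
\end{corollary}

The paper is organized as follows. Section 2 contains the planar counterexample, which shows the gluing method in its simplest form. In Section 3 we exhibit a stratified medium close to $C_*$ with a characteristic root that has a square root singularity. Theorems \ref{T1} and \ref{T2} are proved in Section 4, and Theorem \ref{T3} and its corollary in Section 5. The proofs of three lemmas are deferred to Section 6.

The gluing of waves of increasing frequency is the method of Pli\'s and Cohen (see \cite{Pl} and \cite[\S13.6]{Ho}), and Alinhac \cite{Al} combined it with geometrical optics. The use of a branch point whose position depends on the direction of the wave, and of a toroidal support, also goes back to \cite{Pl}. The covariance of the principal part of \eqref{eq} was used in \cite{MR}. Our task is to realize this mechanism with a real, symmetric, positive tensor and no lower order terms at our disposal, and then to close the solution up into an eigenfunction. On the positive side, double characteristics in two variables were studied by Douglis \cite{Do} and, for scalar operators with non-smooth roots, by Watanabe \cite{Wa}. Our proof uses a Carleman weight built from the discriminant of the roots. Its construction employs the length scale of Fefferman and Phong \cite{FP}, and is related to the integrability of derivatives of roots found in \cite{CJS}.

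\textbf{Notation.} We write $X\lesssim Y$ if $X\le cY$ with $c$ independent of the parameters that are made large or small, and $X\sim Y$ if also $Y\lesssim X$. The product $\xi\cdot\zeta$ is bilinear on $\mathbb C^d$. For real symmetric matrices, $E:F=\sum E_{kl}F_{kl}$ and $(F\otimes E)X=(E:X)F$.

\section{Planar tensors with H\"older continuous gradient.}

All our examples are found by constructing the strain and the stress first, and the tensor afterwards. If $E\ne0$ and $F$ are real symmetric matrices, then
\begin{equation}\label{absorb}
\mathcal K[E,F]=\frac{F\otimes E+E\otimes F}{|E|^2}-\frac{(F:E)\,E\otimes E}{|E|^4}
\end{equation}
has the symmetries of an elasticity tensor, maps $E$ to $F$, and has size $O(|F|/|E|)$.

\begin{proposition}\label{sharp}
On a strip $\{(x,t)\in\R^2:|t|<\ell\}$ there exist an elasticity tensor $C\in\bigcap_{\alpha<1}C^{1,\alpha}$ and a smooth solution $\bu\not\equiv0$ of $\Delta_C\bu=0$ such that $C=C_*$ and $\bu=0$ for $t\le0$.
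\end{proposition}

\begin{proof}
For large $j$ let $\delta_j=(j\log^2j)^{-1}$, $t_j=\sum_{i\ge j}\delta_i$ and $\tau_j=j^4$. Choose smooth functions $r_j(t)>0$ with $|\partial_t^k(r_j-1)|\le c_kj^{-1}\delta_j^{-k}$ and
\[
r_j^2=1-\frac8j\quad\text{for }t\ge t_j-\frac{\delta_j}3,\qquad
r_j^2=1+\frac8{j+1}\quad\text{for }t\le t_{j+1}+\frac{\delta_j}3 .
\]
Define $\varphi_j$ by $\varphi_j'=\tau_jr_j$ and $\varphi_j(t_j)=\varphi_{j-1}(t_j)$, and put $\Psi_j=e^{\varphi_j(t)}\cos\tau_jx$. Then $\Delta^2\Psi_j=b_j(t)\,\partial_x^4\Psi_j$, where $b_j$ equals $(r_j^2-1)^2$ plus terms containing a factor $\tau_j^{-k}\partial_t^kr_j$ with $k\ge1$. Hence $|\partial_t^kb_j|\le c_kj^{-2}\delta_j^{-k}$. For $|t-t_j|\le\delta_j/3$ we have
\begin{equation}\label{cross2}
b_{j-1}=b_j=64j^{-2},\qquad \varphi_{j-1}-\varphi_j=(4j^3+O(j^2))(t-t_j).
\end{equation}
Let $b=b_j$ on $[t_{j+1},t_j]$ and $b=0$ for $t\le0$. Since $b'(t_j)=0$ and $j^{-2}\delta_j^{-1-\alpha}\to0$, we have $b\in C^{1,\alpha}$ for all $\alpha<1$.

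Let $\chi_j(t)$ be cutoffs at scale $\delta_j$, equal to $1$ within distance $\delta_j/10$ of $[t_{j+1},t_j]$ and supported within distance $\delta_j/5$. Put $\Psi=\sum\chi_j\Psi_j$. For large $j$ we have $\varphi_j\le-j^3$ on $\supp\chi_j$, so $\Psi$ extends smoothly by zero to $t\le0$. Dividing the commutator $[\Delta^2,\chi_j]\Psi_j$ by $-\tau_j^2$, we can write
\[
\Delta^2\Psi=\partial_x^2\big(b\,\partial_x^2\Psi+R\big),\qquad R=\sum R_j,
\]
where $R_j$ is supported in $\supp\chi_j'$. By \eqref{cross2}, on each component of this set a neighbour $i=j\pm1$ has $\chi_i=1$ and $\varphi_j\le\varphi_i-j$. So every derivative of $R_j$ is $O(j^{-N}e^{\varphi_i})$ for every $N$.

The stress $\sigma_{11}=\Psi_{tt}$, $\sigma_{12}=-\Psi_{xt}$, $\sigma_{22}=\Psi_{xx}$ is divergence free. On $\supp R_j$ we have $|\sigma_{12}|+|\sigma_{22}|\gtrsim e^{\varphi_i}$. Let $P=\operatorname{diag}(0,1)$, $c_*=\frac{\lambda+2\mu}{4\mu(\lambda+\mu)}$ and
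\[
\eps=C_*^{-1}\sigma-c_*(b\sigma_{22}+R)P .
\]
Then
\[
\partial_t^2\eps_{11}+\partial_x^2\eps_{22}-2\partial_x\partial_t\eps_{12}
=c_*\big(\Delta^2\Psi-\partial_x^2(b\,\partial_x^2\Psi+R)\big)=0 .
\]
By Saint-Venant's theorem $\eps=\eps(\bu)$ for a smooth $\bu$, which vanishes for $t\le0$ after subtracting a rigid motion. Moreover $\eps=S\sigma$ with
\[
S=C_*^{-1}-c_*b\,P\otimes P-c_*\mathcal K[\sigma,RP].
\]
The last term, taken to be zero off $\supp R$, tends to zero with all its derivatives as $t\to0$. We take $C=S^{-1}$ on a thin strip.
\end{proof}

\section{The characteristic roots of a stratified medium.}

In the previous example the two rates $r=(1\pm\sqrt b)^{1/2}$ vary quickly because $b$ oscillates, and this limits the regularity. In dimension 3 the same effect can be obtained in a fixed analytic medium, by changing the direction of the waves.

Dividing \eqref{eq} by $\mu$, we assume in Sections 3 and 4 that $\mu=1$. We use coordinates $(y_1,y_2,t)$, and the index $3$ refers to $t$. Fix a small $\beta>0$ and define $C^0=C^0(t)$ by
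\begin{equation}\label{C0}
C^0\eps:\eps=\lambda(\eps_{11}+\eps_{22}+\eps_{33})^2+2\sum_{k,l}\eps_{kl}^2+4\beta\eps_{12}^2-\beta t\,\eps_{33}^2 .
\end{equation}
Its symbol is the symmetric matrix
\[
A(t,\xi)=(\xi\cdot\xi)\mathrm I+(\lambda+1)\xi\xi^t+\beta vv^t-\beta t\,ww^t,\qquad v=(\xi_2,\xi_1,0)^t,\quad w=(0,0,\xi_3)^t.
\]

Let
\[
t_j=j^{-1/5},\qquad \delta_j=t_j-t_{j+1}\sim t_j^6,\qquad I_j=[t_j-\delta_j,t_j+\delta_j],\qquad \Phi(t)=-t^{-24}/24 .
\]
On $I_j$ we use the variable $s=(t-t_j)/\delta_j$. With $\T=\R/2\pi\mathbb Z$, we denote by $\cS^n$ the class of sequences of smooth functions on $\T^2\times I_j$ whose derivatives in $(y,s)$ of each order, including zero, are $O(t_j^n)$. Finally, let
\[
\theta_j^\infty=(1,0),\ \ \be_j^\infty=(i,0,1)\quad(j\text{ odd}),\qquad
\theta_j^\infty=(0,1),\ \ \be_j^\infty=(0,i,1)\quad(j\text{ even}).
\]

\begin{proposition}\label{roots}
For large $j$ there exist $k_j=\tau_j\theta_j\in\mathbb Z^2$ with $|\theta_j|=1$, and functions $r_j:I_j\to\R$ and $\be_j:I_j\to\mathbb C^3$, with the following properties. We write $\xi_j=(\theta_j,-ir_j)$, $A_j=A(t,\xi_j)$ and $B_j=i\,\partial_{\xi_3}A(t,\xi_j)$.
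\begin{itemize}
\item[(i)] $\tau_j\sim t_j^{-25}$, and $\theta_j-\theta_j^\infty$, $r_j-1$, $\be_j-\be_j^\infty$ tend to zero uniformly. Moreover $\partial_sr_j,\ \partial_s\be_j\in\cS^4$.
\item[(ii)] $A_j\be_j=0$, $(A_j+\bar\be_j\bar\be_j^t)^{-1}\in\cS^0$ and $(\be_j\cdot B_j\be_j)^{-1}\in\cS^{-2}$.
\item[(iii)] If $\varphi_j'=\tau_jr_j$ and $\varphi_j(t_j)=\Phi(t_j)$, then for a constant $c_0>0$
\begin{equation}\label{phase}
\varphi_j(t)=\Phi(t)-(c_0+o(1))\,t_j^{-27}(t-t_j)^2+O(1),\qquad t\in I_j .
\end{equation}
\end{itemize}
\end{proposition}

\begin{proof}
Since \eqref{C0} is symmetric in the indices $1$ and $2$, we only treat odd $j$. For $\xi=(\theta,-ir)$ with $|\theta|=1$, put
\[
q=\xi\cdot\xi=1-r^2,\quad z=\xi_3^2=q-1,\quad p=2\theta_1\theta_2,\quad\gamma=-\beta t,\quad\kappa=\frac{\lambda+1}{\lambda+2}>0 .
\]
The isotropic part of $A$ has determinant $(\lambda+2)q^3$ and inverse $q^{-1}\mathrm I-\kappa q^{-2}\xi\xi^t$. We have $v\cdot v=1$, $v\cdot\xi=p$, $v\cdot w=0$ and $w\cdot w=w\cdot\xi=z$. The formula for the determinant of a rank two perturbation gives $\det A=(\lambda+2)D$, where
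\[
D=(q+\beta)(q^2+\gamma zq-\kappa\gamma z^2)-\beta\kappa p^2(q+\gamma z).
\]
At $p=t=0$ we have $D=q^2(q+\beta)$. By the Weierstrass preparation theorem, near $q=p=t=0$,
\begin{equation}\label{prep}
D=U(q,p,t)\big((q-m(p,t))^2-a(p,t)\big),
\end{equation}
with real analytic $U\ne0$, $m$ and $a$, and $m(0,0)=a(0,0)=0$.

Setting $p=0$ we find $a(0,t)=-\kappa\beta t+O(t^2)$. Setting $t=0$ we find $D=q(q^2+\beta q-\beta\kappa p^2)$. For small $p\ne0$ this has two distinct small real roots, so $a(p,0)>0$. By the intermediate value theorem there are unit vectors $\theta_j^*\to(1,0)$ for which $a=t_j^4$ at $t=t_j$.

Where $a>0$ we select the root
\[
r(\theta,t)=\big(1-m+\sqrt a\,\big)^{1/2}.
\]
Let $k_j$ be a point of $\mathbb Z^2$ nearest to $t_j^{-25}\theta_j^*/r(\theta_j^*,t_j)$, and let $r_j=r(\theta_j,\cdot)$. Since $\theta_j-\theta_j^*=O(t_j^{25})$, at $\theta=\theta_j$ we have $a-t_j^4\in\cS^6$, and therefore $\sqrt a-t_j^2\in\cS^4$. This gives the assertions in (i) about $\tau_j$, $\theta_j$ and $r_j$. It also gives
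\[
\tau_jr_j(t_j)=\Phi'(t_j)+O(t_j^{-2}),\qquad
\tau_j\partial_tr_j=\frac{\tau_j}{2r_j}\Big(\frac{\partial_ta}{2\sqrt a}-\partial_tm\Big)=-\Big(\frac{\kappa\beta}4+o(1)\Big)t_j^{-27}.
\]
As $\Phi''=O(t_j^{-26})$, Taylor's formula proves (iii) with $c_0=\kappa\beta/8$.

The matrices $A_j$ are singular. They converge to $(\lambda+1)\xi\xi^t+\beta vv^t$ with $\xi=(1,0,-i)$ and $v=(0,1,0)$, which has rank two and kernel $\mathbb C\be_j^\infty$. Hence $\adj A_j=c_j\be_j\be_j^t$, where $c_j=(\adj A_j)_{33}$ is bounded away from zero and $\be_j$ is the third column of $\adj A_j$ divided by $c_j$. This vector is an analytic function of $(t,\xi_j)$ and spans $\ker A_j$, which completes (i).

If $(A_j+\bar\be_j\bar\be_j^t)x=0$, multiplying by $\be_j^t$ gives $\bar\be_j\cdot x=0$. Then $A_jx=0$, and so $x=0$. The same holds for the limit matrix, so the inverse is in $\cS^0$. Finally, by Jacobi's formula and \eqref{prep},
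\[
c_j\,\be_j\cdot B_j\be_j=i\,\partial_{\xi_3}\det A=-4(\lambda+2)\,r_jU\sqrt a ,
\]
which proves the last assertion in (ii).
\end{proof}

\section{Proof of Theorems \ref{T1} and \ref{T2}}

We work in curvilinear coordinates. Let $\mathfrak g$ be a smooth metric on $\T^2\times[-\frac14,\frac14]$. We regard displacements as covectors, and stresses and elasticity tensors as contravariant. Thus
\[
\eps(\bu)_{kl}=\tfrac12(\partial_ku_l+\partial_lu_k)-\Gamma^n_{kl}u_n,\qquad
(\Div\sigma)^k=\partial_l\sigma^{kl}+\Gamma^k_{ln}\sigma^{nl}+\Gamma^l_{ln}\sigma^{kn},
\]
and vectors are identified with covectors by means of $\mathfrak g$. Let $C^0$ be the tensor whose components are given by \eqref{C0}, and let
\[
L\bu=\Div\big(C^0\eps(\bu)\big)+\omega^2\bu .
\]
Whatever $\mathfrak g$ is, the second order part of $L$ is $A(t,\partial)$. Formula \eqref{absorb} will be applied to the matrices of components. The following lemma is proved in Section 6.

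\begin{lemma}\label{WKB}
There exist amplitudes $\ba_j$ with $\ba_j-\be_j\in\cS^2$ such that the waves $\bu_j=\ba_je^{ik_j\cdot y+\varphi_j(t)}$ satisfy
\[
|\partial^\alpha L\bu_j|\le c_{\alpha,N}\,t_j^Ne^{\varphi_j}\quad\text{on }\T^2\times I_j,\qquad\text{for all }\alpha,N .
\]
The bounds are uniform for $\mathfrak g$ in a compact set of smooth metrics. If $\mathfrak g$ is constant, $\ba_j$ does not depend on $y$.
\end{lemma}

Let $\chi_j(t)=\chi((t-t_j)/\delta_j)$, where $0\le\chi\le1$ is smooth, equals $1$ on $[-\frac23,\frac23]$ and is supported in $[-\frac34,\frac34]$. For a large odd $J$ and $0<t\le t_J+\delta_J/2$, define
\begin{equation}\label{u0}
\bu^0=\re\sum_{j\ge J}\chi_j\bu_j,\qquad M=\sum_{j\ge J}\chi_j\tau_je^{\varphi_j}.
\end{equation}
At each point at most two terms are present, and they are consecutive. We call a field \emph{negligible} if each of its derivatives is $O(t^NM)$ for every $N$, uniformly in $J$.

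A point of $\supp\chi_j'$ in this range is at distance at least $2\delta_j/3$ from $t_j$, and at most $(\frac13+o(1))\delta_j$ from $t_i$ for $i=j-1$ or $i=j+1$. There $\chi_i=1$, and \eqref{phase} gives $\varphi_j\le\varphi_i-c\,t_j^{-15}$. Together with Lemma \ref{WKB}, this shows that
\begin{equation}\label{negl}
\text{each }L(\chi_j\bu_j)\text{ is negligible},\qquad |\partial^\alpha\bu^0|\le c_\alpha t^{-N_\alpha}M .
\end{equation}
Since $M\lesssim t^{-25}e^{\Phi(t)}$, the field $\bu^0$ extends smoothly by zero to $t\le0$.

Put $\zeta_j=\chi_j\tau_je^{ik_j\cdot y+\varphi_j}$. By Proposition \ref{roots}(i),
\[
\eps(\bu^0)=\re\sum_j\zeta_j\,\be_j^\infty(\be_j^\infty)^t+o(M),\qquad t\to0 .
\]
The entries $11$ and $13$ of the main term are $-\re\zeta_j$ and $-\im\zeta_j$ for the odd index present. The entries $22$ and $23$ are the same quantities for the even index. Hence, for $J$ large,
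\begin{equation}\label{nondeg}
|\eps(\bu^0)|\sim M .
\end{equation}
This is the reason for alternating between two directions. From \eqref{negl} and \eqref{nondeg} we obtain:
\begin{equation}\label{flat}
\begin{gathered}
\text{if $\bu-\bu^0$ and $F$ are negligible, then every derivative}\\
\text{of $\mathcal K[\eps(\bu),F]$ is $O(t^N)$ for every $N$.}
\end{gathered}
\end{equation}

We also need a right inverse of the divergence. For $k\in\mathbb Z^2\setminus\{0\}$ and a vector $\bff$, define the symmetric matrix $F=\mathcal P_k\bff$ as follows, with $l,n\in\{1,2\}$:
\begin{gather*}
F^{33}=0,\qquad F^{l3}=-\frac{ik_lf^3}{|k|^2},\qquad h_l=f^l-\partial_tF^{l3},\\
F^{ln}=-i\,\frac{h_lk_n+k_lh_n}{|k|^2}+i\,\frac{(h\cdot k)k_lk_n}{|k|^4}.
\end{gather*}
The operator $\mathcal P_k$ does not enlarge supports. If $\mathfrak g$ is constant and $\bff=\bff(t)$, then $\Div(e^{ik\cdot y}\mathcal P_k\bff)=e^{ik\cdot y}\bff$.

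\medskip
\emph{Proof of Theorem \ref{T2}.}
Let $d=3$, and take Cartesian coordinates $(y,t)=x$. Then $L(\chi_j\bu_j)=\bff_j(t)e^{ik_j\cdot y}$. The field $F=-\re\sum e^{ik_j\cdot y}\mathcal P_{k_j}\bff_j$ is negligible, and
\[
\Div\big(C^0\eps(\bu^0)+F\big)+\omega^2\bu^0=0 .
\]
Let $C=C^0+\mathcal K[\eps(\bu^0),F]$ for $t>0$, and $C=C^0$ for $t\le0$. By \eqref{flat} this tensor is smooth, and $\Delta_C\bu^0+\omega^2\bu^0=0$. Choosing first $\beta$ and then $\ell$ small, we make $\|C-C_*\|_{C^n(\Omega)}$ as small as we wish. In particular $C$ is positive definite. The statement on the support follows from \eqref{nondeg}.

If $d>3$, we extend $\bu^0$ by zero components, independently of $x_4,\dots,x_d$, and let the same perturbation $C-C_*$ act on the upper left $3\times3$ block of the strain. The only new stress components are $\sigma_{ll}=\lambda\Div\bu^0$ for $l>3$, and they do not contribute to the divergence.
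\hfill$\square$

\medskip
\emph{Proof of Theorem \ref{T1}.}
Since $\omega$ is arbitrary, by translation and dilation it is enough to find $C$ and $\bu$ with $C-C_*$ and $\bu$ supported in $\{|x|<5\}$. We use the toroidal coordinates
\[
x=\big((3+(1+t)\cos y_1)\cos y_2,\ (3+(1+t)\cos y_1)\sin y_2,\ (1+t)\sin y_1\big),\qquad |t|<\tfrac12,
\]
in which the Euclidean metric is
\[
\mathfrak g=(1+t)^2dy_1^2+(3+(1+t)\cos y_1)^2dy_2^2+dt^2 .
\]
We shall join two copies of \eqref{u0}, facing each other, through a thin soft layer.

\underline{STEP 1. The two sides.}
Write $k=k_J$, $\tau=\tau_J$ and $t_c=t_J+5/\tau$. In the rest of this proof $s=\tau(t-t_c)$. Let $\bu^-$ be $e^{-\Phi(t_J)}$ times the field \eqref{u0}, and let $\sigma^-=C^0\eps(\bu^-)$. Carry out the same construction in the coordinates $(y,2t_c-t)$, in which the metric stays in a compact set as $J\to\infty$. Change the sign of the result and call it $(\bu^+,\sigma^+)$. It vanishes for $t\ge2t_c$. We multiply $M$ by the same factor $e^{-\Phi(t_J)}$.

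On $|s|\le7$ all fields will have the form $\re(e^{ik\cdot y}\times\text{amplitude})$. For amplitudes, the symbols $o$ and $O$ refer to $J\to\infty$ and include all derivatives in $(y,s)$. By Proposition \ref{roots}(i) and Lemma \ref{WKB}, the amplitudes of $\bu^\pm$ and $\tau^{-1}\sigma^\pm$ are, up to $o(1)$,
\begin{equation}\label{ends}
e^{5\mp s}(\mp i,0,1)\qquad\text{and}\qquad
2e^{5\mp s}\begin{pmatrix}\pm1&0&i\\0&0&0\\i&0&\mp1\end{pmatrix}.
\end{equation}

\underline{STEP 2. The layer.}
Let $h$ be a smooth odd function, concave on $[0,\infty)$, with $h'(0)\le\frac12$ and $h=1$ on $[3,\infty)$. Define $g>0$ by $g'=-hg$ and $g=e^{5-|s|}$ for $|s|\ge3$. Then $g'$ vanishes only at $0$, and $g''+g\ge g/2$. The function
\[
\varrho=2(g-g'')/g=2(1-h^2+h')
\]
is even, nonincreasing in $|s|$, zero for $|s|\ge3$, and $\varrho(0)>2$. Let $f=g'+\eta\psi$, where $\psi$ is a bump function with $\psi(0)=1$ supported in $\{\varrho>1\}$, and $\eta>0$ is small and fixed. Put $\Lambda=1+\tau^2\omega^{-2}\varrho$. Let $\bu^c$ and $\tau^{-1}\sigma^c$ have the amplitudes
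\[
\Lambda\,(if,0,g)\qquad\text{and}\qquad
\begin{pmatrix}-2g'-\varrho f&0&2ig\\0&0&0\\2ig&0&2g'\end{pmatrix}.
\]
For $\pm s\ge3$ these coincide with \eqref{ends}. Since $k/\tau\to(1,0)$, the amplitude of $\Div\sigma^c$ is $-\tau^2\varrho\,(if,0,g)+o(\tau^2)$. The metric is diagonal, with $\mathfrak g_{11}=1+o(1)$ and $\mathfrak g_{33}=1$. So $\Div\sigma^c+\omega^2\bu^c$ has amplitude $o(\tau^2)$. Also $|\eps(\bu^c)|\lesssim\tau(\Lambda+|\Lambda'|)$, and
\begin{equation}\label{energy}
\tau^{-2}\sigma^c:\eps(\bu^c)=X\cos^2(k\cdot y)+2gY\sin^2(k\cdot y)+o(\Lambda+|\Lambda'|),
\end{equation}
where
\[
X=\Lambda(\varrho f^2+2fg'+2g'^2)+2g\Lambda'g',\qquad Y=\Lambda(f'+g)+\Lambda'f .
\]

We claim that $X,Y\gtrsim\Lambda+|\Lambda'|$ on $|s|\le7$. Note that $\Lambda'g'\ge0$, and that $|\Lambda'|\lesssim\Lambda$ where $\varrho\ge1$. On $\supp\psi$ we have $\varrho f^2+2fg'+2g'^2\ge(f+g')^2+g'^2>0$, because $f(0)\ne0$. Elsewhere this expression equals $(\varrho+4)g'^2>0$. Moreover $Y\ge\Lambda(g/2-O(\eta))+\Lambda'g'$. Thus $X,Y\gtrsim\Lambda+|\Lambda'g'|$. Since $|g'|\gtrsim1$ where $\varrho\le1$, the claim follows.

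\underline{STEP 3. Exact equilibrium.}
Let $(\hat\bu,\hat\sigma)$ equal $(\bu^c,\sigma^c)$ for $|s|\le4$ and $(\bu^\pm,\sigma^\pm)$ for $\pm s\ge5$, with an interpolation by fixed cutoffs in $s$ in between. The residual $\mathbf r=\Div\hat\sigma+\omega^2\hat\bu$ has amplitude $o(\tau^2)$ on $|s|\le7$, and is negligible for $|s|\ge5$. Let $\vartheta(s)$ be a cutoff equal to $1$ on $[-5,5]$ and supported in $(-6,6)$.

If an amplitude $\bff$ is $O(1)$, then $\mathcal P_k\bff=O(\tau^{-1})$. Also $e^{-ik\cdot y}\Div(e^{ik\cdot y}\mathcal P_k\bff)-\bff=O(\tau^{-1})$, because this difference comes only from Christoffel symbols and $y$-derivatives of $\mathcal P_k\bff$. Iterating four times, we find a symmetric field $F$, supported in $|s|<6$ and with amplitude $o(\tau)$, such that $\Div F+\vartheta\mathbf r$ has amplitude $O(\tau^{-2})$. Define
\[
\sigma=\hat\sigma+F,\qquad \bu=-\omega^{-2}\Div\sigma=\hat\bu-\omega^{-2}(\mathbf r+\Div F).
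\]
These fields are smooth, are supported in $0\le t\le2t_c$, and satisfy $\Div\sigma+\omega^2\bu=0$ exactly.

\underline{STEP 4. The tensor.}
It remains to find an elasticity tensor with $C\eps=\sigma$, where $\eps=\eps(\bu)$. These conditions on $C$ are convex. By a partition of unity, it is enough to satisfy them on each set of an open cover.

For $s<-6$, both $\bu-\bu^-$ and $\sigma-C^0\eps$ are negligible. By \eqref{flat}, the tensor $C^0+\mathcal K[\eps,\sigma-C^0\eps]$ is positive definite for large $J$, and continues smoothly as $C^0$ to small negative $t$. The region $s>6$ is treated in the same way.

For $|s|<7$ we have $\sigma=\sigma^c+o(\tau)$ and $\eps=\eps(\bu^c)+o(\tau)$. By \eqref{energy} and the claim, $\sigma:\eps>0$ for large $J$. In particular $\bu\not\equiv0$. Here we take
\[
C=\frac{\sigma\otimes\sigma}{\sigma:\eps}+\mathrm{Id}-\frac{\eps\otimes\eps}{|\eps|^2},
\]
which is positive definite and maps $\eps$ to $\sigma$. Off the shell $0\le t\le2t_c$ we have $\eps=\sigma=0$, and we take $C_*$.
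\hfill$\square$

\section{Proof of Theorem \ref{T3}}

We write $z=(x,t)$, and $\mathbb D$ is the unit disc. Given $\tau\ge1$ and a real weight $\varphi$, put
\[
\|v\|^2=\int_{\mathbb D}e^{2\tau\varphi}|v|^2,\qquad [v]=|v|+\tau^{-1}|\nabla v| .
\]
The characteristic roots need not have continuous branches, so we use \emph{two-valued} objects. Such an object is given near each point by two branches, labelled $\pm$, and the labels may be exchanged from one neighbourhood to another. In its norm, $|v|^2$ means $|v_+|^2+|v_-|^2$. The next two lemmas are proved in Section 6.

\begin{lemma}\label{scalar}
For each $c_1>0$ there is $c_2>0$ with the following property. Let $1\le w\le\tau$ be a function on $\mathbb D$, and let $\varphi\in C^{1,1}$ with $|\nabla\varphi|\le c_1^{-1}$. Let $(p_\pm,v_\pm)$ be a two-valued pair, with $p_\pm$ scalar and Lipschitz, and $v_\pm$ of class $H^1$ with compact support in $\mathbb D$. Suppose that $p=p_\pm$ satisfies
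\begin{equation}\label{hyp}
|\im p|\ge c_1,\quad |p|\le c_1^{-1},\quad |\nabla p|\le c_2w,\quad
\varphi_{tt}-2\re p\,\varphi_{xt}+|p|^2\varphi_{xx}\ge c_1w .
\end{equation}
Then $\|(\tau w)^{1/2}[v_\pm]\|\lesssim\|(\partial_t-p_\pm\partial_x)v_\pm\|$, with a constant depending only on $c_1$.
\end{lemma}

\begin{lemma}\label{weight}
Let $a\in C^{1,1}(\overline{\mathbb D})$ be complex valued and let $T\ge1$. There exist a Lipschitz function $w$, a two-valued Lipschitz function $\pm\nu$, and a real $\psi\in C^{1,1}$ such that
\begin{gather}
1\le w\lesssim T^{1/2},\qquad |\nabla w|\lesssim T^{1/2}w^{3/2},\label{w1}\\
|\nu|\lesssim1,\qquad|\nabla\nu|\lesssim w,\qquad |a-\nu^2|\lesssim w/T,\label{w2}\\
|\psi|+|\nabla\psi|\lesssim1,\qquad \nabla^2\psi=H+O(1),\qquad H\ge0,\qquad w\lesssim1+\tr H .\label{w3}
\end{gather}
The constants depend only on a bound for $\|a\|_{C^{1,1}}$.
\end{lemma}

\emph{Proof of Theorem \ref{T3}.}
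Suppose that $\bu\not\equiv0$. Then $\bu$ vanishes on a disc, with closure in $\Omega$, whose boundary meets $\supp\bu$. After a rigid motion, $0\in\supp\bu$, and near $0$ we have $\bu=0$ for $t>K_1x^2$, with some $K_1>0$.

\underline{STEP 1. Reduction to blocks of size two.}
The vector $W=(\partial_x\bu,\partial_t\bu)$ satisfies
\[
|\partial_tW-\mathcal A\,\partial_xW|\lesssim|\bu|+|W| ,
\]
where $\mathcal A$ is a real $4\times4$ matrix of class $C^{1,1}$. Its eigenvalues are the roots $p$ of the determinant of the symbol of $\Delta_C$ at $\xi=(1,p)$. They are not real and they come in conjugate pairs, so their multiplicity is at most two.

Using the Riesz projections associated with the distinct eigenvalues of $\mathcal A(0)$, we make $\mathcal A$ block diagonal near $0$ by a $C^{1,1}$ change of basis. We also adjoin the components of $\bu$, for which $|(\partial_t-i\partial_x)\bu|\lesssim|W|$. We obtain a vector $v\in H^1$, with the same support as $\bu$, such that $|\partial_tv-A\partial_xv|\lesssim|v|$. Here $A\in C^{1,1}$ is block diagonal, and each block has size one or two and a single, non-real, eigenvalue at the origin.

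Write a block as $m\mathrm I+B$ with $\tr B=0$. Then $B^2$ is a scalar function vanishing at $0$. Replace $z$ by $\eta^2z$, with $\eta$ small. On $\mathbb D$ we then have $\supp v\subset\{t\le x^2/4\}$ and
\begin{equation}\label{small}
|\partial_tv-A\partial_xv|\lesssim\eta^2|v|,\qquad |\nabla A|\lesssim\eta^2,\qquad B^2=\eta^2a\,\mathrm I,\qquad\|a\|_{C^{1,1}}\lesssim1 .
\end{equation}
From now on all implicit constants are independent of $\eta$ and $\tau$.

\underline{STEP 2. The weight.}
Let $\tau$ be large. For each block apply Lemma \ref{weight} with $T=\eta\tau$, and put $p_\pm=m\pm\eta\nu$. For small $\eta$ we have $|p_\pm|\sim|\im p_\pm|\sim1$ and $|\nabla p_\pm|\lesssim\eta w$. Fix $K_2\ge1+\sup|p_\pm|^2$, and let
\[
\varphi_0=t-x^2+K_2t^2,\qquad r_0=(2K_2)^{-1},\qquad \varphi=\varphi_0+c_3\sum_{\text{blocks}}\psi .
\]
Considering the cases $t\le0$ and $0\le t\le x^2/4$, we see that $\varphi_0\le-|z|^2/2$ on $\supp v\cap\{|z|\le r_0\}$.

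The last expression in \eqref{hyp} is at least $2$ for $\varphi_0$. For a matrix $H\ge0$ in place of the Hessian it is $\gtrsim\tr H$, because $|\im p_\pm|\sim|p_\pm|\sim1$. By \eqref{w3} we can therefore fix $c_3>0$, independent of $\eta$ and $\tau$, so that $|\varphi-\varphi_0|\le r_0^2/40$ and this expression for $\varphi$ is $\gtrsim w$ in every block. If $\eta$ is small and $\tau$ is large, Lemma \ref{scalar} applies to $Z_\pm=\partial_t-p_\pm\partial_x$.

\underline{STEP 3. The Carleman estimate.}
We claim that
\begin{equation}\label{carl}
\|U\|\lesssim\|\partial_tU-A\partial_xU\|
\end{equation}
for $U\in H^1$ with compact support in $\mathbb D$. It is enough to consider one block. Put
\[
f=\partial_tU-(m+B)\partial_xU,\quad U_\pm=(B\pm\eta\nu)U,\quad G=(\tau w)^{1/2}\le\tau,\quad R=\|f\|+\eta\|w[U]\| .
\]
We have $Z_\pm U=f+(B\mp\eta\nu)\partial_xU$ and $|\nabla(B\pm\eta\nu)|\lesssim\eta w$. Hence
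\begin{align}
Z_\pm U_\pm&=(B\pm\eta\nu)f+\eta^2(a-\nu^2)\partial_xU+O(\eta w|U|),\label{tri1}\\
Z_\pm U&=f+\partial_xU_\mp+O(\eta w|U|).\label{tri2}
\end{align}
By \eqref{w2}, $\eta^2|a-\nu^2|\lesssim\eta w/\tau$. So Lemma \ref{scalar} and \eqref{tri1} give $\|G[U_\pm]\|\lesssim R$, and in particular $\|G\,\partial_xU_\pm\|\lesssim\tau R$. By \eqref{tri2}, $\|GZ_\pm U\|\lesssim\tau R$.

Next, \eqref{w1} gives $|\nabla G|\lesssim\eta^{1/2}G^2$, and thus $G^2[U]\lesssim G[GU]$. Applying Lemma \ref{scalar} to the pair $(p_\pm,GU)$ we get
\[
\|G^2[U]\|\lesssim\|Z_\pm(GU)\|\lesssim\tau R+\eta^{1/2}\|G^2U\| .
\]
Since $G^2=\tau w$, this says that $\|w[U]\|\lesssim\|f\|+\eta^{1/2}\|w[U]\|$. For small $\eta$ we obtain \eqref{carl}.

\underline{STEP 4. Conclusion.}
Take $U=\chi v$, where $\chi$ is supported in $|z|<r_0$ and equals $1$ for $|z|\le r_0/2$. By \eqref{small} and \eqref{carl}, for a fixed small $\eta$ and all large $\tau$,
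\[
\|\chi v\|\lesssim\big\||\nabla\chi|\,v\big\| .
\]
On the support of the right hand side, $\varphi\le-r_0^2/8+r_0^2/40=-r_0^2/10$. On a neighbourhood of $0$ independent of $\tau$, $\varphi\ge-r_0^2/20$. Letting $\tau\to\infty$ we find that $v=0$ near $0$, which is a contradiction.
\hfill$\square$

\medskip
\emph{Proof of Corollary \ref{cor}.}
Let $B\Subset B'$ be discs centred at the origin with $C=C_*$ outside $B$. An outgoing solution with $\bff=0$ vanishes outside $B$ by Rellich's lemma, and belongs to $H^2_{loc}$ by elliptic regularity. By Theorem \ref{T3} it is zero. The Fredholm alternative (see \cite{Le}, \cite{BHSY}) then gives, for each $F\in L^2$ supported in $\overline B$, a unique outgoing solution of $\Delta_C\bv+\omega^2\bv=\Div F$, with $\|\bv\|_{H^1(B')}\lesssim\|F\|_{L^2}$.

Normalize $|||V|||=1$ and $\int|\bff|^2V^{-1}=1$. Let $\bu_*$ be the outgoing solution of \eqref{free}. Estimate \eqref{MT} with the weight $V+\chi_{B'}$ bounds $\bu_*$ in $L^2(V)$ and in $H^1(B')$. We have $\bu=\bu_*+\bv$, where $\bv$ corresponds to $F=(C_*-C)\eps(\bu_*)$. Thus $\|\bv\|_{H^1(B')}\lesssim1$.

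Let $\chi\in C_0^\infty(B')$ equal $1$ near $\overline B$. Then
\[
\int|\chi\bv|^2V\le2\int\sup_{x_1}|\chi\bv|^2\,dx_2\lesssim\|\chi\bv\|_{H^1}^2\lesssim1 .
\]
Finally, $(1-\chi)\bv$ is an outgoing solution of \eqref{free} whose right hand side lies in $C_0^\infty(B')$ and is bounded in $L^2$. A second application of \eqref{MT}, with the same weight, bounds it in $L^2(V)$.
\hfill$\square$

\section{Proof of the key lemmas.}

\emph{Proof of Lemma \ref{WKB}.}
We omit the index $j$, except in $t_j$, and return to the variable $s=(t-t_j)/\delta$. Let $S=ik\cdot y+\varphi(t)$ and $Q=\tau^{-2}e^{-S}Le^S$. Since $e^{-S}\partial\,e^S=i\tau\xi+\partial$,
\[
Q=-A+(\tau\delta)^{-1}B\,\partial_s+Q',\qquad(\tau\delta)^{-1}\sim t_j^{19}.
\]
Here $Q'$ is a differential operator in $(y,s)$. Each of its coefficients contains one of the factors $\tau^{-1}$, $(\tau\delta)^{-2}$ or $(\tau\delta)^{-1}\partial_sr$, and so belongs to $\cS^{23}$. In particular $Q\be\in\cS^{23}$.

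We claim that for every $\bff\in\cS^n$ there is $\ba\in\cS^{n-21}$ with $Q\ba-\bff\in\cS^{n+2}$. Put
\[
b=\frac{\be\cdot\bff}{\be\cdot B\be}\in\cS^{n-2},\qquad \alpha=\tau\delta\int_0^sb\,ds'\in\cS^{n-21}.
\]
Since $A\be=0$ and $\partial_s\be\in\cS^4$, we have $Q(\alpha\be)-b\,B\be\in\cS^{n+2}$. The vector $\bff'=\bff-b\,B\be\in\cS^{n-2}$ satisfies $\be\cdot\bff'=0$. Let $\ba'=-(A+\bar\be\bar\be^t)^{-1}\bff'\in\cS^{n-2}$. Multiplying the equation for $\ba'$ by $\be^t$ gives $\bar\be\cdot\ba'=0$. Hence $-A\ba'=\bff'$ and $Q\ba'-\bff'\in\cS^{n+17}$. The claim holds with $\ba=\alpha\be+\ba'$.

Starting from $\bff=-Q\be$ and iterating, we find $\ba^{(l)}\in\cS^{2l}$, $l\ge1$, with
\[
Q\big(\be+\ba^{(1)}+\dots+\ba^{(N)}\big)\in\cS^{23+2N}\qquad\text{for all }N .
\]
Let $\ba_j=\be_j+\sum_{l\le N(j)}\ba_j^{(l)}$. We let $N(j)\to\infty$ so slowly that $\|\ba_j^{(l)}\|_{C^l}\le t_j^{2l-1}$ for $l\le N(j)$, the norm being taken in $(y,s)$. Then $\ba$ differs from the $N$-th partial sum by an element of $\cS^{2N+2}$. So $\ba-\be\in\cS^2$ and $Q\ba\in\bigcap_n\cS^n$. Since $\tau$ and $\delta^{-1}$ are bounded by powers of $t_j^{-1}$, the stated estimate follows. Every step is uniform in $\mathfrak g$, and none introduces a dependence on $y$ when $\mathfrak g$ is constant.
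\hfill$\square$

\medskip
\emph{Proof of Lemma \ref{scalar}.}
We may argue componentwise. On a local branch let $h=e^{\tau\varphi}v$, $Z=\partial_t-p\partial_x$, $\bar Z=\partial_t-\bar p\partial_x$, and
\[
X=Zh-\tau(Z\varphi)h=e^{\tau\varphi}Zv,\qquad Y=\bar Zh+\tau(\bar Z\varphi)h .
\]
Since $|\im p|\ge c_1$, we have the pointwise bound
\begin{equation}\label{grad}
|\nabla h|\lesssim|X|+|Y|+\tau|h| .
\end{equation}
Expanding the squares,
\[
|X|^2-|Y|^2=4\im p\,\im(\bar h_th_x)-2\tau\re\big(\bar Z\varphi\;Z|h|^2\big),
\]
and $2\im(\bar h_th_x)=\partial_t\im(\bar hh_x)-\partial_x\im(\bar hh_t)$. Therefore, in the sense of distributions,
\begin{multline*}
|X|^2-|Y|^2=\Div\mathcal J+2\tau\big(\varphi_{tt}-2\re p\,\varphi_{xt}+|p|^2\varphi_{xx}\big)|h|^2\\
+O\big(|\nabla p|\,|h|\,(|\nabla h|+\tau|h|)\big),
\end{multline*}
where $\mathcal J$ is a fixed expression in $p$, $h$, $\nabla h$ and $\nabla\varphi$. The sum $\mathcal J_++\mathcal J_-$ does not depend on the labelling. It is thus a globally defined integrable field with compact support, and its divergence has integral zero.

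Let $G=(\tau w)^{1/2}$, so that $w\le G\le\tau$. By \eqref{grad}, the error term is $\lesssim c_2(|X|^2+|Y|^2+G^2|h|^2)$. Summing over the branches and integrating, for small $c_2$ we obtain
\[
\int\sum_\pm\big(|Y_\pm|^2+G^2|h_\pm|^2\big)\lesssim\int\sum_\pm|X_\pm|^2 .
\]
By \eqref{grad} again, $e^{\tau\varphi}G[v]\lesssim|X|+|Y|+G|h|$, and the lemma follows.
\hfill$\square$

\medskip
\emph{Proof of Lemma \ref{weight}.}
Define
\[
b=(|\nabla a|^2+T^{-1})^{1/2},\qquad\theta=(b/T)^{2/3},\qquad q=|a|+\theta,\qquad w=1+b\,q^{-1/2}.
\]
Then $T^{-1}\le\theta\le b^2\lesssim1$ and $|\nabla b|\lesssim1$. Hence $|\nabla\theta|\lesssim\theta/b\le b$ and $|\nabla q|\lesssim b$. It follows that $w\lesssim T^{1/2}$ and
\[
|\nabla w|\lesssim q^{-1/2}+b^2q^{-3/2}\le T^{1/2}+w^{3/2}b^{1/2}\theta^{-3/4}\lesssim T^{1/2}w^{3/2}.
\]
This is \eqref{w1}.

Let $0\le\chi\le1$ be smooth, with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. Put $\pm\nu=\pm\chi(|a|/\theta)\sqrt a$. This vanishes near the zeros of $a$, and has two Lipschitz branches near any other point. On its support $|a|\sim q$, so $|\nabla\nu|\lesssim b\,q^{-1/2}\le w$. Where $\nu^2\ne a$ we have $|a|\le2\theta$, and there $w\gtrsim b\,\theta^{-1/2}=T\theta\gtrsim T|a-\nu^2|$. This is \eqref{w2}.

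To construct $\psi$, let $f$ be $\re a$ or $\im a$, and put
\[
k=(f^2+T^{-2})^{1/4},\qquad\rho_0=(k^2+|\nabla f|^2)^{1/2}.
\]
Since $|\nabla\rho_0^2|\lesssim|\nabla f|\le\rho_0$, the positive function $\rho_0$ has a bounded Lipschitz constant. By a partition of unity on discs of radius a small multiple of $\rho_0$, there is a smooth $\rho\sim\rho_0$ with $|\nabla\rho|\lesssim1$ and $|\nabla^2\rho|\lesssim\rho^{-1}$. Let
\[
\psi_f=F(f)/\rho,\qquad F(f)=(f^2+T^{-2})^{3/4}=k^3 .
\]
We have $|F'|\lesssim k$, $F''\ge\frac34k^{-1}$ and $k+|\nabla f|\sim\rho\lesssim1$. Consequently $|\psi_f|+|\nabla\psi_f|\lesssim1$ and
\[
\nabla^2\psi_f=H_f+O(1),\qquad H_f=\rho^{-1}F''(f)\,\nabla f\,(\nabla f)^t\ge0 .
\]
Where $|\nabla f|\ge k$ we have $\tr H_f\gtrsim|\nabla f|/k$. So $|\nabla f|/k\lesssim1+\tr H_f$ everywhere. Finally $q\ge|f|+T^{-1}\ge k^2$, which gives $w\lesssim1+\sum_f|\nabla f|/k$. Thus \eqref{w3} holds with $\psi=\psi_{\re a}+\psi_{\im a}$.
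\hfill$\square$

\end{document}
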